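\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Nw}{\mathcal N_{\infty}}
\newcommand{\Nn}{\mathcal N_{2}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\price}{\operatorname{price}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\fw}{\operatorname{out}}
\newcommand{\bw}{\operatorname{in}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A $\widetilde\Theta(m^{3/2})$ Bound on the Straight Line Complexity\\ of Minimum-Cost Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a logarithmic factor, how many line segments are needed to follow the central path of a minimum-cost flow problem within a polynomially wide neighborhood. On $m$ arcs with arbitrary real costs and capacities, $O(m^{3/2}\log m)$ segments always suffice, and $\Omega(m^{3/2})$ can be necessary. The previous upper bound was quadratic. The lower bound applies to every self-concordant barrier and every extended formulation, so path-following interior point methods need a superlinear number of iterations on networks. For the narrow $\ell_2$-neighborhood, we lower the upper bound from $\widetilde O(m^{5/2})$ to $\widetilde O(m^{7/4})$.

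Our approach describes the central path by the strong components of a residual graph that is filtered by capacity and by cost. Each coordinate of the path may bend linearly often, and earlier analyses pay for these bends separately. We show that most of them coincide. Specifically, over a short range of capacities, each strong component either grows by a constant factor or is governed by forward and backward searches from one fixed pivot vertex.
\end{abstract}

\section{Introduction}
We study the \emph{central path} of the minimum-cost flow problem with real data. Given a directed graph with $n$ vertices, $m$ arcs and incidence matrix $A$, the problem is
\begin{equation}\label{eq:lp}
\min\{c^\top x: Ax=b,\ x\ge 0\}.
\end{equation}
Arc capacities are handled by a standard transformation. A path-following interior point method (IPM) traces a polygonal curve to the optimum inside a neighborhood of the central path, with one segment per step. The least number of segments of such a curve is the \emph{straight line complexity} (SLC) of the neighborhood~\cite{ADL25}. We ask how large it can be, as a function of $n$ and $m$ alone.

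For general linear programs, the SLC can be exponential. This was shown for the logarithmic barrier by Allamigeon, Benchimol, Gaubert, and Joswig~\cite{ABGJ18}, and for all self-concordant barriers by Allamigeon, Gaubert, and Vandame~\cite{AGV22}. Conversely, Allamigeon, Dadush, Loho, Natura, and V\'egh~\cite{ADL25} gave an IPM whose iteration count is within a polynomial factor of the SLC. This made the SLC a tool for designing strongly polynomial algorithms, notably for linear programs with two nonzero entries per row or column~\cite{DKN24,DKN26}.

For networks, the known analyses rest on a quadratic count. Vavasis and Ye~\cite{VY96} charge the curved parts of the path to $O(m^2)$ \emph{crossover events} between pairs of variables, and obtain $\widetilde O(m^{7/2})$ iterations in the $\ell_2$-neighborhood. Mizuno, Megiddo, and Tsuchiya~\cite{MMT96} gave a linear program with quadratically many such events. Dadush, Huiberts, Natura, and V\'egh~\cite{DHNV20} reduced the number of iterations to $\widetilde O(m^{5/2})$. In polynomially wide neighborhoods, treating one coordinate at a time as in~\cite{DKN24} gives $O(mn)$ segments, which is $O(m^2)$ with capacities. To our knowledge, no better upper bound and no superlinear lower bound was known for networks.

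\paragraph{Our result.}
We show that the correct exponent is $3/2$. The wide neighborhood $\Nw(\eta)$ and the $\ell_2$-neighborhood $\Nn(\beta)$ are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:upper}
For every instance of~\eqref{eq:lp} and every $0<\eta\le 1/(4m^3)$, the SLC of $\Nw(\eta)$ is $O(\min\{m\sqrt n\log n,\ n^2+m\})$. With arc capacities, it is $O(m^{3/2}\log m)$ for every $0<\eta\le 1/(32m^3)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $0<\eta<1$. For all $n\le m\le n^2$, there is an instance of~\eqref{eq:lp} with $O(n)$ vertices and $O(m)$ arcs on which the SLC of $\Nw(\eta)$ is $\Omega(\min\{m\sqrt n,\ n^2\})$. For every $q\ge1$, there is a capacitated instance with $3q$ vertices and $3q^2$ arcs on which it is at least $q^3$. The constants do not depend on $\eta$.
\end{theorem}

The two theorems match up to a logarithmic factor at every density of simple graphs. The lower bound carries over to any self-concordant barrier on any extended formulation (Lemmas~\ref{lem:windows} and~\ref{lem:barrier}). It also applies to $\Nn(\beta)$, for which we prove the first subquadratic upper bound.

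\begin{theorem}\label{thm:narrow}
For every instance of~\eqref{eq:lp} and every $0<\beta<1$, the SLC of $\Nn(\beta)$ is $O(\beta^{-1}mn^{3/4}\log^{3/2}m)$. With arc capacities, it is $O(\beta^{-1}m^{7/4}\log^{3/2}m)$.
\end{theorem}

Dadush, Ma, Natura, and V\'egh~\cite{DMNV26} show that the trust region IPM of Lan, Monteiro, and Tsuchiya~\cite{LMT09} is optimal up to a constant factor in the $\ell_2$-neighborhood. Through their result, which our proofs do not use, Theorem~\ref{thm:narrow} also bounds the iterations of that method.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the definitions. Section~\ref{sec:tools} reduces the shape of the central path to a counting problem about strong components, and solves that problem. Section~\ref{sec:main} gives an overview and then proves the three theorems. Two auxiliary lemmas of a known type are proved in Appendix~\ref{sec:appendix}.

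\paragraph{Note.}
These are bounds on steps, and they do not improve the running time of Orlin's strongly polynomial algorithm~\cite{Orl93}. The lower bound uses numbers with polynomially many bits, and it does not cover potential reduction methods such as~\cite{CKL25}, which need not stay near the central path. For $\Nn(\beta)$, we leave open the gap between the exponents $3/2$ and $7/4$.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notations.}
We write $\log$ for the binary logarithm and $\|\cdot\|$ for the Euclidean norm. Vectors are multiplied coordinatewise, and $\one_S$ is the indicator vector of $S$. The graph $G=(V,E)$ has no loops and $m\ge2$ arcs. We take it to be weakly connected, since identifying one vertex from each component does not change the linear program. Thus $n\le m+1$.

\paragraph{Capacities.}
An arc $(p,q)$ of capacity $u$ and cost $\gamma$ is replaced by a new vertex of demand $u$, which is entered from $p$ at cost $\gamma$ and from $q$ at cost $0$. The demand of $q$ is lowered by $u$. The two new variables are the flow on the arc and its unused capacity, so the linear program is unchanged. If every arc has a capacity, we obtain an instance of~\eqref{eq:lp} with $O(m)$ vertices and $2m$ arcs. Hence the capacitated upper bounds follow from the uncapacitated ones.

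\paragraph{Central path.}
A pair $(x,s)\ge0$ is \emph{feasible} if $Ax=b$ and $s\in c+\operatorname{im}A^\top$. As usual, we assume that a strictly positive feasible pair exists. For each $\mu>0$ there is then a unique feasible pair $(x(\mu),s(\mu))$ with $x(\mu)s(\mu)=\mu\one$. These pairs form a smooth curve, which converges to an optimal pair $(x(0),s(0))$ as $\mu\to0$.

Fix an optimal pair $(x^*,s^*)$ in which $x^*$ is basic, so its support has $k\le n-1$ arcs. Let $\gap(x)=\ip{x}{s^*}=c^\top x-c^\top x^*$. Every feasible pair satisfies
\begin{equation}\label{eq:gap}
\ip xs=\gap(x)+\ip{x^*}{s}.
\end{equation}
In particular, $\mu(x,s)=\ip xs/m$ is an affine function on feasible pairs.

\paragraph{Neighborhoods.}
Ranging over feasible pairs, define
\[
\Nw(\eta)=\{(x,s): xs\ge\eta\,\mu(x,s)\one\},\qquad
\Nn(\beta)=\{(x,s):\|xs-\mu(x,s)\one\|\le\beta\,\mu(x,s)\}.
\]
Note that $\Nn(\beta)\subseteq\Nw(1-\beta)$. The SLC of a neighborhood is the least $q$ such that every point of the central path is joined to an optimal pair by a polygonal curve in the neighborhood with at most $q$ segments.

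\paragraph{Residual graph.}
The residual graph $H$ at $x^*$ has two kinds of arcs. The \emph{forward} arcs $e_1,\dots,e_m$ are the arcs of $G$, sorted so that their prices $\sigma_j=s^*_{e_j}$ are nondecreasing. The \emph{backward} arcs $r_1,\dots,r_k$ are the reversals of the arcs in the support of $x^*$, sorted so that the corresponding flow values $u_1,\dots,u_k$ are nonincreasing. Put $u_0=\infty$. By complementarity, the forward twin of each backward arc has price $0$.

For a directed cycle $Z$ of $H$, let $\capa(Z)$ be the least $u_i$ over its backward arcs, or $\infty$ if there are none. Let $\price(Z)$ be the largest $\sigma_j$ over its forward arcs. The \emph{level} of an arc $e\in E$ at $\mu>0$ is
\[
h_e(\mu)=\max_{Z\ni e}\ \min\{\capa(Z),\ \mu/\price(Z)\},
\]
where $\mu/0=\infty$. Levels are finite, because a strictly positive $s$ shows that every directed cycle of $G$ has positive cost.

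\paragraph{Critical cells.}
For a \emph{column} $0\le i\le k$ and a \emph{row} $0\le j\le m$, let $H[i,j]$ be the graph on $V$ with arcs $r_1,\dots,r_i,e_1,\dots,e_j$. Let $\rho(i,j)$ be its number of strong components. For $e\in E$, let $y_e(i)$ be the least $j$ such that $e$ lies on a directed cycle of $H[i,j]$, or $\infty$ if there is none. The function $y_e$ is nonincreasing. A cell $(i,j)$ with $i,j\ge1$ is
\begin{itemize}
\item a \emph{corner} of $e$ if $y_e(i)<y_e(i-1)$ and $j\in\{y_e(i),y_e(i-1)\}$;
\item \emph{skew} if $\rho(i,j-1)-\rho(i,j)\ne\rho(i-1,j-1)-\rho(i-1,j)$.
\end{itemize}
An arc has at most two corners in any row. A cell is \emph{critical} if it is skew or is a corner of some arc. The positive numbers $u_i\sigma_j$ given by critical cells are the \emph{critical values}. They split $(0,\infty)$ into open intervals, which we call \emph{phases}.

\section{Useful Structural Tools}\label{sec:tools}

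The first lemma says that levels approximate the central path. It is the network case of the approximation by circuits in~\cite{DKN24}, and we prove it in Appendix~\ref{sec:appendix} to fix the constants.

\begin{lemma}\label{lem:approx}
For every $e\in E$ and $\mu>0$, we have $h_e(\mu)>0$ and
\[
\frac{h_e(\mu)}{2m}\le x_e(\mu)\le 2m^2h_e(\mu),\qquad
\frac{\mu}{2m^2h_e(\mu)}\le s_e(\mu)\le\frac{2m\mu}{h_e(\mu)}.
\]
\end{lemma}

The second lemma describes the levels within a phase.

\begin{lemma}\label{lem:phase}
\leavevmode
\begin{enumerate}
\item[(a)] For each $e$, the half-line $(0,\infty)$ splits at critical values into at most $2n$ intervals, on each of which $h_e$ is either constant or proportional to $\mu$.
\item[(b)] For each phase $I$, there is one spanning tree of $G$, with directions ignored, that has maximum weight with respect to $h(\mu)$ for all $\mu\in I$.
\end{enumerate}
\end{lemma}

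The grid has $km$ cells, and one arc can have $\Omega(k)$ corners. Our main tool shows that the total number of critical cells is nevertheless much smaller than $km$.

\begin{lemma}\label{lem:count}
The number $Q$ of critical cells is $O(m\sqrt k\log n)$, and is at most $2kn+m$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:phase}}

\paragraph{Proof of (a).}
Set $y_e(-1)=\infty$, and let $i_1<\dots<i_D$ be the columns $i\ge0$ with $y_e(i)<y_e(i-1)$. Then $D\le k+1\le n$. Put $U_t=u_{i_t}$ and $P_t=\sigma_{y_e(i_t)}$. Both sequences are nonincreasing. For every $t$, some cycle through $e$ has capacity at least $U_t$ and price at most $P_t$. Conversely, every cycle through $e$ has capacity at most $U_t$ and price at least $P_t$ for some $t$. Hence
\[
h_e(\mu)=\max_t\min\{U_t,\mu/P_t\}.
\]
With $P_0=\infty$ and $U_{D+1}=0$, it follows that
\[
h_e(\mu)=U_t\ \text{ on }[U_tP_t,\,U_tP_{t-1}],\qquad
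h_e(\mu)=\mu/P_t\ \text{ on }[U_{t+1}P_t,\,U_tP_t].
\]
These $2D$ intervals cover $(0,\infty)$. Each finite positive endpoint comes from a corner $(i_t,y_e(i_t))$ or $(i_t,y_e(i_t-1))$.

\paragraph{Proof of (b).}
Let $B$ be the set of arcs whose level is constant on $I$, and let $N=E\setminus B$. Fix $\mu\in I$ and $\theta>0$. Let $E_>$ be the set of arcs of level greater than $\theta$, and let $B_\theta\subseteq B$ and $N_\theta\subseteq N$ consist of the arcs of level exactly $\theta$. Writing $\rk$ for the rank in the graphic matroid, we first show that
\begin{equation}\label{eq:modular}
\rk(E_>\cup B_\theta\cup N_\theta)+\rk(E_>)=\rk(E_>\cup B_\theta)+\rk(E_>\cup N_\theta).
\end{equation}

Let $i_0$ and $i_1$ count the indices $i\ge1$ with $u_i>\theta$ and with $u_i\ge\theta$, respectively. Let $j_0$ and $j_1$ count the indices with $\sigma_j<\mu/\theta$ and with $\sigma_j\le\mu/\theta$. Let $E[i,j]$ be the set of forward arcs on directed cycles of $H[i,j]$. By the definition of levels,
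\[
E[i_0,j_0]=E_>,\qquad E[i_1,j_1]=E_>\cup B_\theta\cup N_\theta.
\]
An arc lies in $E[i_1,j_0]$ exactly when its level is at least $\theta$ slightly below $\mu$. It lies in $E[i_0,j_1]$ exactly when its level exceeds $\theta$ slightly above $\mu$. Therefore
\[
E[i_1,j_0]=E_>\cup B_\theta,\qquad E[i_0,j_1]=E_>\cup N_\theta.
\]
For $j\ge j_0$, the graph $H[i,j]$ contains the forward twin of each of its backward arcs. So the weak components of $(V,E[i,j])$ are the strong components of $H[i,j]$, and $\rk(E[i,j])=n-\rho(i,j)$. Every cell of $(i_0,i_1]\times(j_0,j_1]$ has $u_i\sigma_j=\mu$, and so is not skew. Summing the resulting equalities over these cells gives~\eqref{eq:modular}.

Now let $T$ be a maximum spanning tree at some point of $I$. It is maximum at $\mu$ if and only if $h_f(\mu)\ge h_e(\mu)$ whenever $e\notin T$ and $f$ lies on the fundamental cycle of $e$. Suppose this fails somewhere in $I$. Then at some $\mu\in I$ the tree is still maximum, and such a pair has a common level $\theta$, with one arc in $B$ and the other in $N$. Say $e\in B_\theta$ and $f\in N_\theta$; the other case is symmetric. The only cycle in $T+e$ contains $f$, so
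\[
\rk(E_>\cup B_\theta)\ge|T\cap E_>|+|T\cap B_\theta|+1,\qquad
\rk(E_>\cup N_\theta)\ge|T\cap E_>|+|T\cap N_\theta|.
\]
Since $T$ is maximum, the left side of~\eqref{eq:modular} equals $2|T\cap E_>|+|T\cap B_\theta|+|T\cap N_\theta|$. This is a contradiction.

\subsection{Proof of Lemma~\ref{lem:count}}

For a fixed column, the strong components over all rows form the hierarchy studied by Tarjan~\cite{Tar83}. We track how this hierarchy changes from column to column. We use throughout that if adding an arc merges strong components, then they all merge into the component containing that arc.

\paragraph{The bound $2kn+m$.}
Each column $i$ has fewer than $n$ rows with $\rho(i,j)<\rho(i,j-1)$. If $(i,j)$ is skew, or is a corner of an arc other than $e_j$, then $j$ is such a row for column $i$ or for column $i-1$. The arc $e_j$ has at most one corner in row $j$, because $y_{e_j}\ge j$. The bound follows.

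\paragraph{Blocks and stable rows.}
Assume $k\ge1$ and let $\ell=\lceil\sqrt k\rceil$. Split the columns $1,\dots,k$ into at most $\ell$ \emph{blocks}, each of at most $\ell$ consecutive columns. Let $C(i,j)$ be the strong component of $H[i,j]$ that contains both ends of $e_j$, and let $C(i,j)=\emptyset$ if there is none. This set can only grow with $i$.

Fix a block $(a,a']$, and call the arcs $r_i$ with $a<i\le a'$ \emph{new}. A row $j\ge1$ is
\begin{itemize}
\item \emph{idle} if $C(a',j)=\emptyset$;
\item \emph{stable} if $|C(a',j)|<\frac32|C(a,j)|$;
\item \emph{growing} otherwise.
\end{itemize}
An idle row has no critical cell in the block. Each row is growing in $O(\log n)$ blocks. A stable row has \emph{class} $t$ if $2^t\le|C(a,j)|<2^{t+1}$. There are at most $\log n$ classes, and a row of class $t$ satisfies
\begin{equation}\label{eq:growth}
|C(a',j)\setminus C(a,j)|<2^t.
\end{equation}

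\begin{claim}\label{clm:groups}
The stable rows can be partitioned into groups $g$, each with a set $W_g\subseteq V$ and a \emph{pivot} $z_g$, such that:
\begin{enumerate}
\item[(a)] $z_g\in C(a,j)\subseteq C(a',j)\subseteq W_g$ for every row $j$ of $g$;
\item[(b)] every vertex lies in $W_g$ for at most $\log n$ groups $g$.
\end{enumerate}
\end{claim}
\begin{proof}
Fix a class $t$. Let $j'<j$ be rows of this class such that $C(a',j')$ meets $C(a',j)$. The first set is strongly connected in $H[a',j]$, so it is contained in the second. Then $C(a,j')$ is a subset of $C(a',j)$ with at least $2^t$ vertices, so it meets $C(a,j)$ by~\eqref{eq:growth}. As it is strongly connected in $H[a,j]$, we get $C(a,j')\subseteq C(a,j)$.

In particular, the sets $C(a',j)$ of class $t$ form a laminar family. For each maximal member $W$, form a group $g$ from the rows of class $t$ with $C(a',j)\subseteq W$, and put $W_g=W$. The maximal members of one class are disjoint, which gives (b).

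Let $j^*$ be the largest row of $g$. Then $C(a',j^*)=W$, so $C(a,j)\subseteq C(a,j^*)$ for every row $j$ of $g$. These subsets each have at least $2^t$ vertices, while $|C(a,j^*)|<2^{t+1}$. Hence any two of them intersect, and they form a chain. Choose $z_g$ in the smallest one.
\end{proof}

\paragraph{Shared and private rows.}
We search forward and backward from each pivot, using only the arcs present before the block. For $v\in W_g$, define
\[
\fw_g(v)=\min\{j: z_g\text{ reaches }v\text{ in }H[a,j]\},\qquad
\bw_g(v)=\min\{j: v\text{ reaches }z_g\text{ in }H[a,j]\}.
\]
Over all groups with $v\in W_g$, the finite values among these are the \emph{private rows} of $v$. There are at most $2\log n$ of them. A row is \emph{shared} if it is growing or is a private row of an end of a new arc. So at most $4\ell\log n$ rows are shared without being growing.

For a row $j$ of group $g$ and a column $a\le i\le a'$, the component of $z_g$ in $H[i,j]$ is $C(i,j)$. Let $J(i,j)$ be the set of its vertices that are not strongly connected to $z_g$ in $H[i,j-1]$.

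\begin{claim}\label{clm:private}
Let $j$ be a stable row that is not shared. If $a\le i\le a'$ and $v\in J(i,j)$, then $j$ is a private row of $v$.
\end{claim}
\begin{proof}
Let $g$ be the group of $j$. In $H[i,j-1]$, either $z_g$ does not reach $v$, or $v$ does not reach $z_g$. Reversing all arcs exchanges the two cases, so assume the first.

Take a simple path from $z_g$ to $v$ in $H[i,j]$. It stays inside $C(i,j)\subseteq W_g$, and it must use $e_j$. Follow it from the head of $e_j$ until it ends or is about to use a new arc, and let $w$ be the vertex reached. The head of $e_j$ and the pivot both lie in $C(a,j)$. Hence $z_g$ reaches $w$ in $H[a,j]$, that is, $\fw_g(w)\le j$.

The part of the path after $w$ lies in $H[i,j-1]$. If $\fw_g(w)<j$, then $z_g$ would reach $v$ in $H[i,j-1]$. So $\fw_g(w)=j$, and $j$ is a private row of $w$. Since $j$ is not shared, $w$ is not the tail of a new arc. Therefore $w=v$.
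\end{proof}

\paragraph{Counting within a block.}
Each shared row contains at most $\ell$ cells of the block. Consider a critical cell $(i,j)$ of the block whose row is stable and not shared. There are three cases.
\begin{itemize}
\item \emph{The cell is a corner of $e_j$.} There are at most $m$ such cells.

\item \emph{The cell is a corner of $e\ne e_j$.} Then $y_e(i')=j$ for some $i'\in\{i-1,i\}$. The ends of $e$ lie in $C(i',j)$, but in different components of $H[i',j-1]$. So one of them lies in $J(i',j)$, and $j$ is a private row of that end by Claim~\ref{clm:private}. Each arc has at most $4\log n$ such rows, with at most two corners in each. This gives at most $8m\log n$ cells.

\item \emph{The cell is skew.} For $a\le i'\le a'$, the difference $\rho(i',j-1)-\rho(i',j)$ is the number of components of $H[i',j-1]$ inside $J(i',j)$. Thus either $J(i,j)\ne J(i-1,j)$, or the two sets are equal and $r_i$ merges components inside them. In the latter case the ends of $r_i$ lie in $J(i,j)$, so Claim~\ref{clm:private} would make $j$ shared. Hence some vertex $v$ enters or leaves $J(\cdot,j)$ at column $i$, and $j$ is a private row of $v$. The first row in which $v$ is strongly connected to the pivot is nonincreasing in the column. So $v$ enters and leaves $J(\cdot,j)$ at most once each. This gives at most $4n\log n$ cells.
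\end{itemize}

\paragraph{Summing over blocks.}
Over all blocks, the growing rows contribute $O(\ell m\log n)$ cells. In each block, the remaining rows contribute $O((\ell^2+m+n)\log n)$ cells. There are at most $\ell$ blocks, and $\ell^2+n=O(m)$. The total is therefore $O(m\ell\log n)$, as claimed.

\section{The Main Bounds}\label{sec:main}

We begin with an overview. Both upper bounds are attained by chords of the central path. In the wide neighborhood, one chord per phase is enough. In the $\ell_2$-neighborhood, we must also follow changes by constant factors, which levels do not record. The fixed spanning tree of Lemma~\ref{lem:phase} confines these changes to the ends of phases, and an energy identity limits their total size. The lower bound comes from a graph in which every triangle forces its own bend.

\paragraph{Recap of \cite{ADL25}.}
A stretch of the central path is \emph{polarized} if the coordinates split into a set $B$ on which $x$ is roughly constant and a set $N$ on which $s$ is roughly constant. Such a stretch is essentially straight. By Lemmas~\ref{lem:approx} and~\ref{lem:phase}, every phase is polarized. From now on, for a given phase, $B$ is the set of arcs of constant level and $N$ is the set of arcs of level proportional to $\mu$.

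\subsection{The Wide Neighborhood}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\mu_1<\mu_0$ lie in the closure of a phase. Let $(x,s)$ be the point that divides the chord between the corresponding central pairs with weight $t$ on $\mu_0$. Then $\mu:=\mu(x,s)=t\mu_0+(1-t)\mu_1$.

Within the phase, each lower bound of Lemma~\ref{lem:approx} is either constant or proportional to $\mu$. These bounds extend to the closure by continuity, and they are preserved by convex combinations. Hence
\[
x_es_e\ge\frac{h_e(\mu)}{2m}\cdot\frac{\mu}{2m^2h_e(\mu)}=\frac{\mu}{4m^3}
\]
whenever $\mu>0$, and the chord lies in $\Nw(1/(4m^3))$. One chord per phase leads from any central pair to $(x(0),s(0))$. This takes at most $Q+1$ segments, and Lemma~\ref{lem:count} completes the proof.
\end{proof}

\subsection{The $\ell_2$-Neighborhood}

Let $\tau_e=d\ln x_e/d\ln\mu$, so that $1-\tau_e=d\ln s_e/d\ln\mu$. Write $X=\operatorname{diag}(x(\mu))$ and $L=X^{-1}\ker A$. Differentiating the feasibility constraints shows that $\tau\in L$ and $\one-\tau\in X\operatorname{im}A^\top=L^\perp$. Thus $\tau=\Pi\one$, where $\Pi$ is the orthogonal projection onto $L$. Within a phase, we measure the deviation from a straight line by
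\begin{equation}\label{eq:delta}
\delta=\tau-\one_N=\Pi\one_B-(\mathrm{Id}-\Pi)\one_N.
\end{equation}

\begin{claim}\label{clm:chord}
Let $\mu_1<\mu_0$ lie in the closure of a phase, with $\int_{\mu_1}^{\mu_0}\|\delta\|\,d\ln\mu\le\beta/2$. Then the chord between the corresponding central pairs lies in $\Nn(\beta)$.
\end{claim}
\begin{proof}
The neighborhood is closed, so we may assume $\mu_1>0$. Let $d_e=\ln(x_e(\mu_0)/x_e(\mu_1))$ for $e\in B$, and $d_e=\ln(s_e(\mu_0)/s_e(\mu_1))$ for $e\in N$. Then $\|d\|\le\beta/2$. In both cases,
\[
x_e(\mu_0)s_e(\mu_1)+x_e(\mu_1)s_e(\mu_0)=\mu_1\exp(d_e)+\mu_0\exp(-d_e).
\]
At the point of the chord with $\mu=t\mu_0+(1-t)\mu_1$, we obtain
\[
x_es_e-\mu=t(1-t)\big(\mu_1(\exp(d_e)-1)+\mu_0(\exp(-d_e)-1)\big).
\]
Since $t(1-t)(\mu_0+\mu_1)\le\mu$ and $|d_e|\le1/2$, this is at most $2|d_e|\mu$ in absolute value.
\end{proof}

It remains to bound $\int\|\delta\|\,d\ln\mu$. We first bound the integral of the square. Related potential arguments for a single polarized stretch appear in~\cite{ADL25,DMNV26}.

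\begin{claim}\label{clm:energy}
$\int_0^\infty\|\delta\|^2\,d\ln\mu\le 2mn\ln(4m^3)$.
\end{claim}
\begin{proof}
Since $\tau=\Pi\one$, we have $\|\tau\|^2=\ip\tau\one$. Therefore
\[
\|\delta\|^2=\sum_{e\in B}\tau_e+\sum_{e\in N}(1-\tau_e).
\]
Integrate over a compact range of $\mu$, one arc at a time, using the at most $2n$ intervals of Lemma~\ref{lem:phase}(a). Where $h_e$ is constant, the arc contributes the change in $\ln x_e$. Where $h_e$ is proportional to $\mu$, it contributes the change in $\ln s_e$. By Lemma~\ref{lem:approx}, each change is at most $\ln(4m^3)$. Now let the range grow.
\end{proof}

Next we show that $\delta$ is negligible away from the ends of a phase.

\begin{claim}\label{clm:far}
In a phase $I=(\mu_-,\mu_+)$, we have $\|\delta\|\le16m^5\max\{\mu_-/\mu,\ \mu/\mu_+\}$.
\end{claim}
\begin{proof}
Fix $\mu\in I$, write $x=x(\mu)$, and let $\varepsilon=4m^4\max\{\mu_-/\mu,\mu/\mu_+\}$. Let $T$ be the tree from Lemma~\ref{lem:phase}(b). For $e\notin T$, let $\chi^e$ be the signed incidence vector of its fundamental cycle, with $\chi^e_e=1$, and put $g^e=x_eX^{-1}\chi^e$. Every $w\in L$ equals $\sum_{e\notin T}w_eg^e$.

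If $\chi^e_f\ne0$, then $h_f\ge h_e$ throughout $I$. Suppose in addition that one of $e,f$ lies in $B$ and the other in $N$. Comparing the two levels near the appropriate end of $I$ gives $h_e(\mu)/h_f(\mu)\le\max\{\mu_-/\mu,\mu/\mu_+\}$. By Lemma~\ref{lem:approx},
\begin{equation}\label{eq:cross}
|g^e_f|=x_e/x_f\le\varepsilon/m.
\end{equation}

\emph{The term $\Pi\one_B$.} For $e\in N\setminus T$, \eqref{eq:cross} gives $|\ip{\one_B}{g^e}|\le\varepsilon$. For $e\in B\setminus T$, it gives $|\ip{\one_N}{g^e}|\le\varepsilon$. In the latter case we also bound $\ip\one{g^e}$. The quantity $\ip{s(\nu)}{\chi^e}=\ip c{\chi^e}$ does not depend on $\nu$. So for every $\nu\in I$,
\[
|\ip\one{g^e}|=\frac{x_e}{\mu}\,|\ip{s(\nu)}{\chi^e}|
\le\frac{2m^2h_e}{\mu}\cdot m\cdot\frac{2m\nu}{h_e}=\frac{4m^4\nu}{\mu}.
\]
Letting $\nu\to\mu_-$ bounds this by $\varepsilon$. Hence $|\ip{\one_B}{g^e}|\le2\varepsilon$ for all $e\notin T$. It follows that $\ip{\one_B}w\le2\varepsilon\sqrt m$ for every unit vector $w\in L$, so $\|\Pi\one_B\|\le2\varepsilon\sqrt m$.

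\emph{The term $(\mathrm{Id}-\Pi)\one_N$.} Let $w=\sum_{e\in N\setminus T}g^e\in L$. It agrees with $\one_N$ outside $T$. For $f\in T\cap B$, \eqref{eq:cross} gives $|w_f|\le\varepsilon$. For $f\in T\cap N$, consider
\[
\kappa_f=x_f(\nu)-\sum_{e\notin T}\chi^e_f\,x_e(\nu),
\]
which does not depend on $\nu$. For $\nu\in I$, each of its at most $m$ nonzero terms has absolute value at most $2m^2h_f(\nu)\le4m^3x_f\,\nu/\mu$. Letting $\nu\to\mu_-$ gives $|\kappa_f|\le\varepsilon x_f$. Consequently
\[
|w_f-1|=\Big|\frac{\kappa_f}{x_f}+\sum_{e\in B\setminus T}g^e_f\Big|\le2\varepsilon.
\]
Thus $\|(\mathrm{Id}-\Pi)\one_N\|\le\|\one_N-w\|\le2\varepsilon\sqrt m$. The claim now follows from~\eqref{eq:delta}.
\end{proof}

\paragraph{Putting it together.}
We can now prove Theorem~\ref{thm:narrow}. Call $\mu$ \emph{near} if it is within a factor $m^5$ of a critical value. By Claim~\ref{clm:far}, the other values of $\mu$ contribute at most $32$ per phase to $\int\|\delta\|\,d\ln\mu$. The near values have total length at most $10Q\ln m$ on the scale $\ln\mu$. By Cauchy--Schwarz and Claim~\ref{clm:energy},
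\[
\int_0^\infty\|\delta\|\,d\ln\mu\le32(Q+1)+\sqrt{10Q\ln m\cdot2mn\ln(4m^3)}
=O\big(1+\sqrt{Qmn}\,\log m\big),
\]
where we used $Q\le mn$. Cut the path at every critical value, and also whenever the integral has grown by $\beta/2$ since the last cut. By Claim~\ref{clm:chord}, the resulting chords lie in $\Nn(\beta)$. There are $O(\beta^{-1}(1+\sqrt{Qmn}\log m))$ of them, which is $O(\beta^{-1}mn^{3/4}\log^{3/2}m)$ by Lemma~\ref{lem:count}.

\subsection{The Lower Bound}

Call a feasible flow $x$ \emph{$\eta$-fat} if $x\ge\eta x'$ for every feasible flow $x'$ with $c^\top x'\le c^\top x$. In the terminology of~\cite{ADL25}, such a flow is within a factor $\eta$ of the max central path. The notion does not refer to a barrier or to a formulation.

\paragraph{The instance.}
Fix positive integers $n_1,n_2,n_3$ and a number $0<\eta<1$. Let $M=\lceil6/\eta\rceil$ and $K=M^2$. The vertices are $v_t$, $w_i$ and $z_j$ for $0\le t<n_1$, $0\le i<n_2$ and $0\le j<n_3$. All demands are zero. The arcs are:
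\begin{itemize}
\item $(v_t,w_i)$, with cost $0$ and capacity $u_{t,i}=K^{(tn_2+i)n_3}$;
\item $(w_i,z_j)$, with cost $0$ and no capacity bound;
\item $(z_j,v_t)$, with cost $c_{t,j}=K^{tn_3+j}$ and no capacity bound.
\end{itemize}
The optimal cost is $0$. The $n_1n_2n_3$ products
\[
u_{t,i}\,c_{t,j}=K^{(t(n_2+1)+i)n_3+j}
\]
are distinct powers of $K$. A small flow around every triangle is strictly feasible. After the capacities are transformed away, the graph is acyclic, so the dual is strictly feasible too.

\begin{lemma}\label{lem:windows}
Consider a polygonal curve of feasible flows of this instance, all of whose points of positive cost are $\eta$-fat. Suppose it starts at a cost of at least $\eta$ times the maximum cost, and ends at cost $0$. Then it has at least $n_1n_2n_3$ segments.
\end{lemma}
\begin{proof}
Fix a triple $(t,i,j)$, and write $u=u_{t,i}$, $\gamma=c_{t,j}$ and $e=(w_i,z_j)$. We first show that every feasible flow $x$ of cost $g$ satisfies
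\begin{equation}\label{eq:test}
x_e\le\min\{u,\ g/\gamma\}+\frac{2u}{K}+\frac{g}{K\gamma}.
\end{equation}
Decompose $x$ into simple directed cycles, and consider those through $e$.
\begin{itemize}
\item If the cycle visits no $v_{t'}$ with $t'\ne t$, it is the triangle $v_tw_iz_j$. This triangle carries at most $\min\{u,g/\gamma\}$.
\item If it visits some $v_{t'}$ with $t'<t$, it uses an arc of capacity below $u$. The capacities are distinct powers of $K$, so these cycles carry at most $2u/K$ in total.
\item If it visits some $v_{t'}$ with $t'>t$, it uses an arc of cost at least $K\gamma$. These cycles carry at most $g/(K\gamma)$ in total.
\end{itemize}
This proves~\eqref{eq:test}.

Call the open interval $(u\gamma/M,\ u\gamma M)$ the \emph{window} of the triple. Suppose one segment of the curve has points with costs at both ends of the window. By~\eqref{eq:test}, $x_e\le3u/M$ at the cheaper point, and $x_e\le2u$ at the more expensive one. The point between them of cost $u\gamma$ puts weight $1/(M+1)$ on the more expensive one, so there $x_e\le5u/M<\eta u$. But sending $u$ units around the triangle $v_tw_iz_j$ is feasible and also costs $u\gamma$. This contradicts fatness.

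The windows are pairwise disjoint. Let $K^{\lambda}$ be the largest of the products. The maximum cost is at least $K^\lambda$, so the curve starts at cost at least $K^\lambda/M=K^{\lambda-1}M$. It therefore crosses every window except possibly the highest, and it must have a vertex with cost inside each window that it crosses. This gives at least $n_1n_2n_3-1$ interior vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
After the capacities are transformed away, the instance has
\[
n'=n_1+n_2+n_3+n_1n_2\ \text{ vertices and }\ m'=2n_1n_2+(n_1+n_2)n_3\ \text{ arcs}.
\]
Build it with $\eta/(2m')$ in place of $\eta$. Let $(x,s)\in\Nw(\eta)$ with $\gap(x)>0$, and let $x'$ be a feasible flow with $c^\top x'\le c^\top x$. By~\eqref{eq:gap},
\[
x'_es_e\le\ip{x'}s\le\ip xs\le m'x_es_e/\eta.
\]
Since $s_e>0$, the flow $x$ is $(\eta/m')$-fat.

Next, take $\mu$ larger than the maximum cost. For every feasible $x'$, \eqref{eq:gap} gives $\ip{x'}{s(\mu)}\le2m'\mu$, and so $x(\mu)\ge x'/(2m')$. Thus $x(\mu)$ has at least a $1/(2m')$ fraction of the maximum cost. By Lemma~\ref{lem:windows}, the SLC of $\Nw(\eta)$ is at least $n_1n_2n_3$.

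For the first statement, take $n_1=n_2=\lceil\sqrt n\rceil$ and $n_3=\min\{n,\lceil m/\sqrt n\rceil\}$. Then $n'=O(n)$ and $m'=O(m)$. For the second, take $n_1=n_2=n_3=q$.
\end{proof}

\paragraph{Other barriers.}
Lemma~\ref{lem:windows} uses only fatness. The following observation, of a kind used in~\cite{AGV22,ADL25}, therefore extends the lower bound to arbitrary barriers and extended formulations. We prove it in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:barrier}
Let $F$ be a $\nu$-self-concordant barrier for a compact convex set that is mapped affinely onto the set of feasible flows. For $t\ge0$, let $p_t$ minimize $t\cdot\gap+F$. Every point within distance $1/2$ of $p_t$, in the local norm at $p_t$, maps to a $1/(12\nu)$-fat flow. If $t=0$, the gap of this flow is at least $1/(8\nu)$ times the maximum gap.
\end{lemma}

Taking $\eta=1/(12\nu)$ in the construction, any method that starts near the analytic center, and whose segments stay this close to its own central path, needs $n_1n_2n_3$ steps.

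\begin{thebibliography}{DMNV26}
\bibitem[ABGJ18]{ABGJ18} X.~Allamigeon, P.~Benchimol, S.~Gaubert, and M.~Joswig. Log-barrier interior point methods are not strongly polynomial. \emph{SIAM J. Appl. Algebra Geom.}, 2018.
\bibitem[ADL+25]{ADL25} X.~Allamigeon, D.~Dadush, G.~Loho, B.~Natura, and L.~A. V\'egh. Interior point methods are not worse than simplex. \emph{SIAM J. Comput.}, 2025.
\bibitem[AGV22]{AGV22} X.~Allamigeon, S.~Gaubert, and N.~Vandame. No self-concordant barrier interior point method is strongly polynomial. \emph{STOC}, 2022.
\bibitem[CKL+25]{CKL25} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{J. ACM}, 2025.
\bibitem[DHNV20]{DHNV20} D.~Dadush, S.~Huiberts, B.~Natura, and L.~A. V\'egh. A scaling-invariant algorithm for linear programming whose running time depends only on the constraint matrix. \emph{STOC}, 2020.
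\bibitem[DKN+24]{DKN24} D.~Dadush, Z.~K. Koh, B.~Natura, N.~Olver, and L.~A. V\'egh. A strongly polynomial algorithm for linear programs with at most two nonzero entries per row or column. \emph{STOC}, 2024.
\bibitem[DKN+26]{DKN26} D.~Dadush, Z.~K. Koh, B.~Natura, N.~Olver, and L.~A. V\'egh. Solving classes of linear programs with strongly polynomial straight line complexity in strongly polynomial time. arXiv:2610.26073, 2026.
\bibitem[DMNV26]{DMNV26} D.~Dadush, H.~Ma, B.~Natura, and L.~A. V\'egh. Trust region interior point methods: optimal $\ell_2$- and faster wide-neighborhood path following. \emph{STOC}, 2026.
\bibitem[LMT09]{LMT09} G.~Lan, R.~D.~C. Monteiro, and T.~Tsuchiya. A polynomial predictor-corrector trust-region algorithm for linear programming. \emph{SIAM J. Optim.}, 2009.
\bibitem[MMT96]{MMT96} S.~Mizuno, N.~Megiddo, and T.~Tsuchiya. A linear programming instance with many crossover events. \emph{J. Complexity}, 1996.
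\bibitem[Nes04]{Nes04} Y.~Nesterov. \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.
\bibitem[Orl93]{Orl93} J.~B. Orlin. A faster strongly polynomial minimum cost flow algorithm. \emph{Oper. Res.}, 1993.
\bibitem[Tar83]{Tar83} R.~E. Tarjan. An improved algorithm for hierarchical clustering using strong components. \emph{Inform. Process. Lett.}, 1983.
\bibitem[VY96]{VY96} S.~A. Vavasis and Y.~Ye.\ A primal-dual interior point method whose running time depends only on the constraint matrix. \emph{Math. Program.}, 1996.
\end{thebibliography}

\appendix
\section{Omitted Proofs}\label{sec:appendix}

\subsection{Proof of Lemma~\ref{lem:approx}}
By~\eqref{eq:gap}, both $\gap(x(\mu))$ and $\ip{x^*}{s(\mu)}$ are at most $m\mu$.

For the upper bound on $x_e$, decompose the circulation $x(\mu)-x^*$ conformally into at most $m$ directed cycles $Z$ of $H$, with amounts $\xi_Z$. Since $x(\mu)\ge0$, we have $\xi_Z\le\capa(Z)$. Every forward arc of $Z$ carries at least $\xi_Z$ in $x(\mu)$, so $\xi_Z\price(Z)\le\gap(x(\mu))\le m\mu$. Thus $\xi_Z\le mh_e(\mu)$ whenever $e\in Z$. Also $x^*_e\le h_e(\mu)$: if $x^*_e>0$, then $e$ and its reversal form a cycle of capacity $x^*_e$ and price $0$. Hence $x_e(\mu)\le(m^2+1)h_e(\mu)\le2m^2h_e(\mu)$. In particular, $h_e(\mu)>0$.

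For the lower bound, let $Z$ attain $\xi=h_e(\mu)$, and obtain $x'$ from $x^*$ by sending $\xi$ units around $Z$. Then $x'$ is feasible and $\gap(x')\le m\xi\price(Z)\le m\mu$. Moreover $x'_e\ge\xi$. This holds also if $Z$ consists of $e$ and its reversal, since then $x'_e=x^*_e\ge\xi$. By~\eqref{eq:gap},
\[
\xi s_e(\mu)\le\ip{x'}{s(\mu)}\le2m\mu,
\]
so $x_e(\mu)\ge\xi/(2m)$. The bounds on $s_e(\mu)=\mu/x_e(\mu)$ follow.

\subsection{Proof of Lemma~\ref{lem:barrier}}
We use two standard facts about a barrier with parameter $\nu\ge1$~\cite[Theorems 4.1.5 and 4.2.5]{Nes04}. Let $p$ be an interior point.
\begin{itemize}
\item The unit ball of the local norm at $p$ lies in the domain. Hence every affine function $\phi$ that is nonnegative on the domain satisfies $|\phi(p')-\phi(p)|\le\phi(p)\|p'-p\|_p$.
\item If $p'$ lies in the domain and $\ip{\nabla F(p)}{p'-p}\ge0$, then $\|p'-p\|_p\le\nu+2\sqrt\nu\le3\nu$.
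\end{itemize}
Together, they give $\phi(p')\le4\nu\,\phi(p)$ for all such $\phi$ and $p'$.

Let $p=p_t$, let $\bar x$ be its flow, and let $x$ be the flow of a point within local distance $1/2$ of $p$. By the first fact, $x\ge\bar x/2$ and $\frac12\gap(\bar x)\le\gap(x)\le\frac32\gap(\bar x)$. Let $x'$ be feasible with $\gap(x')\le\gap(x)$. The flow $\frac23x'+\frac13x^*$ has gap at most $\gap(\bar x)$. Since $\nabla F(p)=-t\nabla\gap$, any preimage $p'$ of this flow satisfies $\ip{\nabla F(p)}{p'-p}\ge0$. Therefore
\[
\tfrac23x'\le4\nu\bar x\le8\nu x,
\]
and $x$ is $1/(12\nu)$-fat. If $t=0$, then $\nabla F(p)=0$ and the second fact applies to every $p'$. So the maximum gap is at most $4\nu\gap(\bar x)\le8\nu\gap(x)$.

\end{document}
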